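\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\bdd}{\partial}
\newcommand{\hP}{\widehat P}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hD}{\widehat D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Reducible surgeries with large lens space summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cabling Conjecture, for all knots, at every integer slope that has no prime factor below $200$. More precisely, if Dehn surgery on a nontrivial knot $K$ in $S^3$ is reducible, then at least one of two things happens:
\begin{itemize}
\item $K$ is a cable knot and the surgery is along the cabling slope.
\item The surgered manifold has a lens space summand of order at most $200$.
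\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

The Cabling Conjecture of Gonz\'alez-Acu\~na and Short~\cite{GAS} asserts that surgery on a nontrivial knot in $S^3$ is reducible only when the knot is a cable and the slope is that of the cabling annulus. It has been verified for many classes of knots, including satellite knots~\cite{Sch}, alternating knots~\cite{MT}, symmetric knots~\cite{EM,HS} and knots of bridge number at most five~\cite{Grove}. Blair, Campisi, Johnson, Taylor and Tomova proved it for knots of bridge distance at least three~\cite{BCJTT2}, and this was one motivation for their description of the links of distance two~\cite{BCJTT}.

Less is known when nothing is assumed about the knot. A reducing slope $r$ is an integer~\cite{GL1} and is not $0$~\cite{Ga}. The surgered manifold $K(r)$ has a lens space summand, so $r\neq\pm1$~\cite{GL2}, and it has at most three prime summands~\cite{How}. A counterexample would satisfy $|r|\le 2g(K)-1$~\cite{MS}, and the conjecture holds if $K(r)$ is a connected sum of lens spaces~\cite{Gr}. As far as we know, there was no integer $r$ with $|r|\ge2$ at which the conjecture had been established for all knots.

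Our main result gives an absolute bound on a lens space summand of any counterexample. (Torus knots count as cables. The \emph{order} of a lens space is the order of its fundamental group, and neither $S^3$ nor $S^1\times S^2$ is a lens space.)

\begin{theorem}\label{thm:main}
Let $K$ be a nontrivial knot in $S^3$ and suppose that $K(r)$ is reducible. Then at least one of the following is true:
\begin{enumerate}
\item $K$ is a cable knot and $r$ is the slope of the cabling annulus, or
\item $K(r)$ has a lens space summand of order at most $200$.
\end{enumerate}
\end{theorem}

This settles the conjecture on a set of slopes of positive density, which contains all but finitely many primes.

\begin{corollary}\label{coro:main}
Let $K$ be a nontrivial knot and let $r$ be an integer for which $K(r)$ is reducible. Then $K$ is a cable knot with cabling slope $r$ in each of the following cases:
\begin{enumerate}
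\item $r$ has no prime factor below $200$.
\item $|r|>200$ and $K(r)$ is the connected sum of a lens space and an integer homology sphere.
\end{enumerate}
\end{corollary}

We do not prove the whole conjecture. The constant $200$ has not been optimized, but the method says nothing about the smallest lens spaces, such as $\mathbb{RP}^3$.

The proof shows that, when (2) fails, the core of the surgery is obtained by banding together the components of a split link. We start with a great web, in the sense of Gordon and Luecke. If its Scharlemann cycles have length $l$, we find a family of edges, parallel in the reducing sphere, that passes through all but a fraction $4/l$ of its vertices. For large $l$, two counting arguments in the tree dual to the reducing sphere turn this family into the band.

Several ingredients are borrowed. We rely on Hoffman's theorem on great cycles~\cite{Ho}. The valence count and the divisibility in Lemma~\ref{lem:balance} are due to Zufelt~\cite{Z}, and two-cornered faces were studied by Lee, Oh and Teragaito~\cite{LOT}. Our count of gaps is a version of Klyachko's argument~\cite{Kl}, and we count subwords as Brooks does~\cite{Br}. Lemma~\ref{lem:band} is in the spirit of Thompson's proof of Property~P for band sums~\cite{Th}.

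Section~\ref{sect:constr} sets up the web and the tree and treats band sums. Section~\ref{sect:web} produces the family of parallel edges. Theorem~\ref{thm:main} and Corollary~\ref{coro:main} are proved in Section~\ref{sect:proof}.

\section{Definitions and Constructions}
\label{sect:constr}

\subsection{Reducing spheres}
Throughout, $K$ is a nontrivial knot with exterior $X$, the manifold $M=K(r)$ is reducible, and $k\subset M$ is the core of the surgery solid torus. Since $r$ is a nonzero integer~\cite{GL1,Ga}, the group $H_1(M)$ is finite and a meridian of $K$ is isotopic in $M$ to $k$. In particular, $k$ normally generates $\pi_1(M)$.

Among the essential spheres in $M$, choose one, $\hP$, that meets $k$ in the least number $p=2n$ of points. Then $P=\hP\cap X$ is incompressible and boundary-incompressible. The sphere $\hP$ cuts $M$ into pieces $Z_1$ and $Z_2$, and both have nontrivial fundamental group by the Poincar\'e Conjecture~\cite{MoT}. Give the points of $\hP\cap k$ the \emph{labels} $1,\dots,p$ in order along $k$, read modulo $p$. They cut $k$ into arcs $(x,x+1)$, which lie alternately in $Z_1$ and $Z_2$.

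If $p=2$, then $P$ is an essential annulus of integer slope and Conclusion~(1) of Theorem~\ref{thm:main} holds. By Greene's theorem~\cite{Gr}, it also holds if $M$ is a connected sum of two lens spaces. We therefore assume from now on that
\begin{equation}\tag{$*$}
p\ge4\quad\text{and $M$ is not a connected sum of two lens spaces.}
\end{equation}

\subsection{Webs}
Let $\hQ$ be a sphere in $S^3$ transverse to $K$ and put $Q=\hQ\cap X$. Arrange that $Q$ is transverse to $P$ and that each component of $\bdd Q$ meets each component of $\bdd P$ once. The arcs of $P\cap Q$ are the edges of a graph in $\hQ$ whose vertices are the meridian disks of $K$ in $\hQ$. Each end of an edge takes the label of the component of $\bdd P$ containing it, so the labels $1,\dots,p$ appear in order around each vertex. The arc of a vertex between the labels $x$ and $x+1$ is a \emph{corner} $(x,x+1)$.

The next theorem combines Gabai's thin position argument~\cite{Ga} with the theorem of Gordon and Luecke on great webs~\cite{GL2,GL3}; see also~\cite{Go,Z}.

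\begin{theorem}\label{thm:web}
The sphere $\hQ$ can be chosen so that no arc of $P\cap Q$ is boundary parallel in $P$ or in $Q$, no circle of $P\cap Q$ bounds a disk in $Q$, and there is a disk $\hD\subset\hQ$ with these properties:
\begin{itemize}
\item $K$ crosses $\hD$ at least once, and always in the same direction;
\item fewer than $p$ of the edge ends at the vertices in $\hD$ belong to edges that leave $\hD$.
\end{itemize}
\end{theorem}

Fix such a disk and put $D=\hD\cap X$. The \emph{web} $\Lambda$ consists of the vertices and edges contained in $\hD$. Let $v$ be its number of vertices. The edge ends in the second item are \emph{ghosts}. By the parity rule~\cite{CGLS}, each edge of $\Lambda$ has one even and one odd label.

A \emph{face} of a subgraph of $\Lambda$ is a complementary region in $\hD$ that misses $\bdd\hD$. A \emph{Scharlemann face} is a disk face of $\Lambda$ whose corners all have the same labels. An \emph{$x$-cycle} is a directed cycle in $\Lambda$ each of whose edges has the label $x$ at its tail. Since $\hP$ is minimal and $p\ge4$, Hoffman's theorem applies.

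\begin{theorem}[Hoffman \cite{Ho}]\label{thm:hoffman}
For every label $x$, each $x$-cycle in $\Lambda$ bounds a Scharlemann face.
\end{theorem}

The edges of $\Lambda$ also form a bipartite graph $\Lambda_P$ in $\hP$, whose vertices are the labels. Around each vertex of $\Lambda_P$ there are $v$ \emph{positions}, one for each vertex of $\Lambda$, and each is occupied by an edge or by a ghost. The positions occur in the order in which $K$ meets $\hD$, clockwise at the labels of one parity and counterclockwise at the others.

\subsection{Gaps}
Orient each side of an edge of $\Lambda$ as part of the boundary of the adjacent region, with the convention that boundaries of regions run along corners in the direction of decreasing labels. If a side runs from the label $x$ to the label $y$, its \emph{gap} is the cyclic interval $\{x+1,\dots,y-1\}$. Every label other than $x$ and $y$ lies in the gap of exactly one side of the edge.

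In the boundary of a disk face of $\Lambda$, a side ending at $y$ is followed by a side starting at $y-1$. Successive gaps are thus consecutive intervals, and together they cover every label the same number of times. This number is zero exactly for Scharlemann faces.

\subsection{The dual tree}
Let $\widetilde X$ be the universal cover of $X$. Let $\cT$ be the tree with an edge for each lift of $P$ and a vertex for each complementary region. A plane of $\bdd\widetilde X$ crosses a sequence of lifts of $P$, and these are distinct because $P$ is essential. They form an oriented line in $\cT$, called an \emph{axis}, along which the edges are labeled periodically by $1,\dots,p$.

A path or a disk in $D$ lifts to $\widetilde X$ and so maps to $\cT$. Arcs of $D\cap P$ go to edges of $\cT$, and the boundary of a vertex of $\Lambda$ runs along an axis. An edge of $\Lambda$ gives two axes that traverse a common edge of $\cT$ in opposite directions. Edges that are parallel in $P$ give the same configuration, up to the action of $\pi_1(X)$.

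Let $E$ and $E'$ be edges at a vertex of $\cT$ lying over $Z_i$. A path from $E$ to $E'$ through this region projects to an arc in $Z_i$ with its ends on the sphere $\hP$, and so determines an element of $\pi_1(Z_i)$. We call this element the \emph{letter} of the turn, and regard it as a member of the disjoint union $\pi_1(Z_1)\sqcup\pi_1(Z_2)$. The geodesic between two edges of $\cT$ then spells a \emph{word}, with one letter for each vertex that it passes. Words are sequences of letters and are never simplified. They are invariant under $\pi_1(X)$, and reversing a geodesic replaces its word $U$ by the formal inverse $U^{-1}$. One period of an axis spells a word $w$ of length $p$ that represents $k$ in $\pi_1(M)=\pi_1(Z_1)*\pi_1(Z_2)$.

\subsection{Banding}
The following configuration is the one that we will eventually find in the web.

\begin{lemma}\label{lem:band}
Suppose that $\Lambda$ contains $n$ edges, parallel in $D$, with labels $x+1,\dots,x+n$ at one end and $x,x-1,\dots,x-n+1$ at the other. Suppose also that the arcs $(x,x+1)$ and $(x+n,x+n+1)$ of $k$ lie on opposite sides of $\hP$. Then $K$ is a cable knot and $r$ is the cabling slope.
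\end{lemma}

\begin{proof}
The rectangle in $D$ between the first and last edges extends radially across the surgery solid torus to a band $\beta\subset M$. Because the $2n$ labels are distinct, $\beta$ is embedded and meets $k$ exactly in its two long sides. Close up the arcs $(x,x+1)$ and $(x+n,x+n+1)$ with the short sides of $\beta$, and push the results slightly off $\hP$, lengthening $\beta$. This gives knots $k_1\subset Z_1$ and $k_2\subset Z_2$ whose band sum along $\beta$ is $k$.

Let $\delta\subset\hP$ be a regular neighborhood of one of the $n$ edges together with its two vertices, and let $\gamma=\bdd\delta$. The curve $\gamma$ is essential in $P$, so it is not null-homotopic in $X$. Let $X_\gamma$ be the result of surgery on $\gamma\subset X$ with the framing given by $\delta$. The twice-punctured disk $\delta\cap X$ closes up to an annulus in $X_\gamma$. Cutting $X_\gamma$ along this annulus yields the exterior in $M$ of the link obtained from $k$ by cutting $\beta$ along $\delta$, and the two copies of the annulus lie on different boundary tori. Retracting the two halves of $\beta$ shows that this link is $k_1\cup k_2$, which is split. A splitting sphere separates the two copies of the annulus, so it is nonseparating in $X_\gamma$.

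Refilling $\bdd X$ along the meridian of $K$, we find a nonseparating sphere in a manifold obtained by surgery on the knot $\gamma\subset S^3$. By Gabai's theorem~\cite{Ga}, $\gamma$ is unknotted. Thus $K$ lies in the solid torus $V$ complementary to $\gamma$. It does not lie in a ball in $V$, since $\gamma$ is not null-homotopic in $X$. Surgery on $K$ turns $V$ into the exterior of $\gamma$ in $M$, which is reducible because $\gamma$ bounds a disk in $M$. Scharlemann~\cite{Sch} proved that if a knot in a solid torus lies in no ball and has a reducible surgery, then it is cabled and the slope is that of the cabling annulus. The lemma follows.
\end{proof}

\section{Parallel edges in the web}
\label{sect:web}

The goal of this section is Lemma~\ref{lem:wide}, which finds a large family of edges that are parallel in $P$. The first two lemmas are known~\cite{GL4,Ho,Z}, and we include their short proofs.

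\begin{lemma}\label{lem:trees}
After a cyclic relabeling, the following hold.
\begin{enumerate}
\item $\Lambda$ has a Scharlemann face. Every Scharlemann face has corners $(p,1)$, and all have the same number $l$ of edges, which is the order of a lens space summand of $M$.
\item Each label $x\in\{2,\dots,p-1\}$ has exactly one ghost, and the edges with label $x$ form a spanning tree $T_x$ of $\Lambda$. The labels $1$ and $p$ have no ghosts.
\end{enumerate}
\end{lemma}

\begin{proof}
Some label $x$ has no ghost. Leaving each vertex by its edge labeled $x$ produces an $x$-cycle, and so a Scharlemann face $f$. It has $l\ge2$ edges, and its corners run along an arc $H$ of $k$, say in $Z_1$. A regular neighborhood of $\hP\cup H\cup f$ is a twice-punctured lens space of order $l$. Its boundary sphere inside $Z_1$ meets $k$ in $p-2$ points and therefore bounds a ball. Hence $Z_1$ is a punctured lens space of order $l$.

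By $(*)$, there is no Scharlemann face in $Z_2$. Suppose that $f'$ is a Scharlemann face on another arc $H'\subset Z_1$. Its edges lie in a disk of $\hP$ missing the edges of $f$. A neighborhood of the union of this disk, $H'$ and $f'$ is a punctured lens space that can be pushed into the ball above, which is absurd. This proves (1).

By Theorem~\ref{thm:hoffman} there is no $x$-cycle for $2\le x\le p-1$, so following the edges labeled $x$ from any vertex leads to a ghost. The number of ghosts is even and less than $p$. Hence each of these $p-2$ labels has just one ghost, and (2) follows.
\end{proof}

Call the labels $2,\dots,p-1$ \emph{regular}. In $\Lambda_P$ they have valence $v-1$, while $1$ and $p$ have valence $v$. Since $\Lambda$ is connected, its faces are disks, and we may shrink $\hD$ to a regular neighborhood of the union of $\Lambda$ and its faces.

\begin{lemma}\label{lem:balance}
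Let $\Delta\subset\hP$ be a disk bounded by two edges joining $x$ to $y$, and suppose that every vertex in its interior is regular. Then equally many edges enter the interior of $\Delta$ at $x$ and at $y$. Moreover, $v=lt$ for an integer $t$, and the vertices of any Scharlemann face occupy every $t$-th position.
\end{lemma}

\begin{proof}
Count the edges inside $\Delta$ by their even ends and by their odd ends. The numbers entering at $x$ and at $y$ differ by a multiple of $v-1$. Both are at most $v-2$, so they are equal.

Let $u_1,\dots,u_l$ be the vertices of a Scharlemann face, with the label $1$ at $u_i$ joined to the label $p$ at $u_{i+1}$. These edges are disjoint in $\hP$, so $u_i\mapsto u_{i+1}$ preserves the cyclic order of positions. By the first statement, the interval of positions from $u_i$ to the next vertex of the face has the same length as the corresponding interval for $u_{i+1}$. All $l$ intervals therefore have the same length.
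\end{proof}

For the rest of this section, assume $l\ge5$. A \emph{cusp} is the side of an edge of a Scharlemann face that faces away from that face. Its gap consists of all the regular labels. A face is \emph{two-cornered} if each of its corners is $(1,2)$ or $(p-1,p)$. We will use the following observation twice.

\begin{itemize}
\item[$(\dagger)$] Let $F$ be a face of $\Lambda$ that is not a Scharlemann face, and let $x$ be regular. If every side of $F$ whose gap contains $x$ is a cusp, then $F$ has a cusp and is two-cornered.
\end{itemize}

Indeed, the gaps of $F$ cover all labels equally often, so those of its other sides contain no regular label. By the parity rule, each of them is empty or equal to $\{p,1\}$.

\begin{lemma}\label{lem:bigon}
Every two-cornered face of $\Lambda$ is a bigon with one corner of each kind.
\end{lemma}

\begin{proof}
We first find one such bigon. Suppose that $\Lambda$ has $N$ faces, of which $s$ are Scharlemann faces, and fix a regular label $x$. There are $N$ edges outside $T_x$, so there are $N$ sides whose gap contains $x$. Of these, $sl$ are cusps. Hence $(\dagger)$ applies to at least $(N-s)-(N-sl)=s(l-1)$ faces. As there are only $sl$ cusps, at least $s(l-2)$ of these faces have exactly one cusp.

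If such a face is not a bigon, the side just before or just after its cusp has empty gap. So at some vertex of a Scharlemann face $f$, either the edge labeled $2$ has the label $1$ at its other end, or the edge labeled $p-1$ has the label $p$ at its other end.

Each alternative occurs at most once for a given $f$. To see this for the first, consider the region of $\hP$ cut out by the edges of $f$ that contains the vertex $2$. Only $t-1$ edges enter it at the vertex $1$. Two edges of the kind described would bound a disk in this region, entered by at most $t-3$ edges at $1$ and, allowing for the ghost, by at least $t-2$ edges at $2$. This contradicts Lemma~\ref{lem:balance}. The second alternative is symmetric. Since $s(l-2)>2s$, there is a bigon $F_0$ with corners $(1,2)$ and $(p-1,p)$.

Let $F$ be another two-cornered face. Both $F$ and $F_0$ lie in $Z_2$, where $Z_1$ is the punctured lens space from Lemma~\ref{lem:trees}. Tube $\hP$ along the arcs $(1,2)$ and $(p-1,p)$ to get a genus two surface $S$, and compress $S$ along $F_0$. The resulting torus cobounds a punctured solid torus with $\hP$, and it contains $\bdd F$.

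Suppose $\bdd F$ were essential in the torus. Compressing along $F$ would give a sphere meeting $k$ in $p-4$ points, which must bound a ball in $Z_2$. Then $Z_2$ would be a punctured lens space, $S^3$ or $S^1\times S^2$, and each of these has been excluded. So $\bdd F$ bounds a disk in the torus, and its class in $H_1(S)$ is $0$ or $\pm[\bdd F_0]$. Since $\bdd F$ always crosses a given tube in the same direction, it crosses each tube exactly once.
\end{proof}

The cusps of a Scharlemann face cannot all lie in bigons, for the opposite edges of those bigons would form a cycle in $T_2$. In each Scharlemann face, choose an edge whose cusp does not lie in a bigon. Let $\Lambda^\circ$ be the result of deleting the chosen edges from $\Lambda$.

\begin{lemma}\label{lem:one}
Let $x$ be regular and let $\Gamma$ be a graph with $T_x\subset\Gamma\subset\Lambda^\circ$. Each face of $\Gamma$ has exactly one side whose gap contains $x$, and the region outside $\Gamma$ has none.
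\end{lemma}

\begin{proof}
A face of $\Lambda^\circ$ consists of a non-Scharlemann face $F$ of $\Lambda$, with some Scharlemann faces attached across deleted edges. Suppose that none of its sides has $x$ in its gap. By $(\dagger)$, the face $F$ is two-cornered and contains the cusp of a deleted edge. This contradicts Lemma~\ref{lem:bigon} and the choice of that edge.

So every face of $\Lambda^\circ$ has a side whose gap contains $x$. The number of such sides is the number of edges of $\Lambda^\circ$ outside $T_x$, which is the number of faces. This proves the lemma for $\Lambda^\circ$. Deleting an edge outside $T_x$ merges two different regions and removes exactly one such side, so the general case follows.
\end{proof}

The ghosts cut the part of $D$ outside $\Lambda$ into \emph{outer regions}. Suppose that $x$ and $x+1$ are regular, and follow the outer region that begins at the ghost $x+1$ along the corner $(x,x+1)$. A side of this region that starts at the label $x$ cannot have $x+1$ in its gap, so it ends at the label $x+1$. Consequently:

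\begin{itemize}
\item[$(\ddagger)$] The ghosts meet $\bdd\hD$ in the cyclic order $2,\dots,p-1$, and every edge bordering the outer region between the ghosts $x$ and $x+1$ has labels $x$ and $x+1$.
\end{itemize}

\begin{lemma}\label{lem:wide}
There are regular labels $a<b$ and a family $\cE$ of at least $v-4t$ edges joining $a$ to $b$ that are parallel in $P$.
\end{lemma}

\begin{proof}
Fix a Scharlemann face with vertices $u_1,\dots,u_l$ and edges $e_1,\dots,e_l$, where $e_i$ has the label $1$ at $u_i$ and $e_l$ is the deleted edge. Call the positions $u_1,\dots,u_{l-1}$ \emph{marked}. A \emph{pocket} is a disk $\Delta\subset\hP$ bounded by two edges joining labels $x<y$ in $\{1,\dots,p\}$, such that:
\begin{itemize}
\item both edges leave $x$ at marked positions;
\item no other marked position of $x$ lies in $\Delta$; and
\item every vertex in the interior of $\Delta$ has label strictly between $x$ and $y$.
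\end{itemize}
By Lemma~\ref{lem:balance}, at most $2t-1$ edges enter the interior of a pocket at $x$, and the same holds at $y$. The edges $e_1,\dots,e_{l-1}$ cut $\hP$ into pockets, and since $p\ge4$, one of these has a vertex in its interior. Choose a pocket $\Delta$ whose set $Y$ of interior vertices is nonempty and as small as possible. Put $a=\min Y$ and $b=\max Y$.

Let $\Gamma$ consist of $e_1,\dots,e_{l-1}$ and all edges with a label in $Y$. Fix $i<l$ and apply Lemma~\ref{lem:one} to each label in $Y$. The cusp of $e_i$ lies in a face of $\Gamma$, and no other side of this face has a label of $Y$ in its gap. At $u_i$, the graph $\Gamma$ has no edge end strictly between the labels $1$ and $a$, because no edge enters $\Delta$ at a marked position of $x$. So the side preceding the cusp ends at the label $a$ of $u_i$. Its gap misses $Y$, so it starts at $b$ or at a label outside $Y$. In the latter case it starts at whichever of $x$ and $y$ has parity opposite to that of $a$.

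The latter case occurs for at most two values of $i$. Otherwise two of the edges in question would bound a disk in $\Delta$ containing a third. At least $2t-2$ edges would enter this disk at $a$, and at most $2t-3$ at its other vertex, contrary to Lemma~\ref{lem:balance}.

Thus at least $l-3$ of the edges at marked positions of $a$ go to $b$. They cut $\hP$ into disks. One of these, $\Delta_0$, contains $x$ and $y$, and hence contains the edges at the remaining marked positions of $a$. Every other one is a pocket with fewer interior vertices than $\Delta$, and so has none. It follows that the edges at $a$ outside the interior of $\Delta_0$ all go to $b$ and are parallel in $P$.

At $a$, the interior of $\Delta_0$ contains at most three of the positions $u_1,\dots,u_l$, and so at most $4t-1$ positions altogether. At most one further position is a ghost. This leaves at least $v-4t$ edges.
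\end{proof}

\section{Large lens space summands}
\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $(*)$, and that every lens space summand of $M$ has order greater than $200$. In particular $v\ge l>200$. Let $a$, $b$ and $\cE$ be given by Lemma~\ref{lem:wide}, and direct the edges of $\cE$ from the label $a$ to the label $b$. They lie in the tree $T_a$, and at most one enters and at most one leaves each vertex. So they partition the vertices of $\Lambda$ into directed paths, possibly single vertices, which we call \emph{runs}. The number of runs is
\begin{equation}\label{eq:R}
R=v-|\cE|\le 4t<v/50.
\end{equation}

Write $b-a=2m_+-1$ and $p-(b-a)=2m_--1$, so that $m_++m_-=n+1$. Two labels are \emph{mirror} if their sum is $a+b$ modulo $p$. There are exactly two corners whose labels are mirror, namely
\[
(a+m_+-1,\,a+m_+)\qquad\text{and}\qquad(b+m_--1,\,b+m_-).
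\]
We call these corners, and the corresponding arcs of $k$, \emph{central}.

Let $D'$ be the result of removing from $D$ thin neighborhoods of the edges of $\cE$. It is a disk with one hole for each run. The boundary of the hole for a run $z_1,\dots,z_j$ is the union of two arcs, its \emph{flanks}. The positive flank follows each of $z_j,\dots,z_1$ in turn from the label $a$ up to the label $b$. The negative flank follows each of $z_1,\dots,z_j$ in turn from $b$ up to $a$.

An edge of $\cE$ gives two axes in $\cT$, and the edge labeled $a$ on the first is the edge labeled $b$ on the second. Let $i_+\le m_+-1$ be the largest integer such that the edge $a+d$ of the first is the edge $b-d$ of the second for $0\le d\le i_+$. Define $i_-\le m_--1$ in the same way, using $a-d$ and $b+d$. These integers are the same for all edges of $\cE$, because those edges are parallel in $P$. Say that the positive flanks are \emph{folded} if $i_+=m_+-1$, and similarly for the negative flanks. The image in $\cT$ of the positive flank of a run with $j$ vertices has one of two shapes.

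\begin{itemize}
\item \emph{Folded.} An axis spells $UeU^{-1}$ between $a$ and $b$, where $e$ is the letter of the central arc. The $j$ central corners of the flank map to a single vertex of $\cT$, its \emph{center}. The flank comes in to the center along a ray, goes out and back along $j-1$ rays in succession, and leaves along a last ray. Each ray, read inward, spells $U$.
\item \emph{Unfolded.} An axis spells $U\alpha\eta\alpha'U^{-1}$ between $a$ and $b$, where $U$ has length $i_+$, the symbols $\alpha,\alpha'$ are letters and $\eta$ is a nonempty word. The flank follows a geodesic spelling
\[
U\alpha\,\eta\,(\alpha'\alpha)\,\eta\cdots(\alpha'\alpha)\,\eta\,\alpha'U^{-1},
\]
with $j$ copies of $\eta$. Here $(\alpha'\alpha)$ is a single letter, and at each of these letters the flank leaves the geodesic along a ray and returns. Let $h_+$ be the cyclic word $(\alpha'\alpha)\eta$.
\end{itemize}

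The same description applies to negative flanks. If they are unfolded, it defines a cyclic word $h_-$.

\medskip

{\bf Claim 1:} If an edge of $\Lambda$ and an arc in a flank cobound a disk in $D'$, then the labels of the edge are mirror.

\emph{Proof of Claim 1:} Lift the disk. The two ends of the arc map to the same edge of $\cT$. On a folded flank, the distance to the center determines the label up to mirror image. An unfolded flank repeats an edge of $\cT$ only when going out and back along one ray. The two labels of an edge are different, so in both cases they are mirror.
\qed(Claim 1)

\medskip

A \emph{block} is a maximal set of ghosts that have consecutive labels and lie at a single vertex. Let $\nu$ be the number of blocks.

\medskip

{\bf Claim 2:} $\nu\le4R+1$.

\emph{Proof of Claim 2:} Cut $D'$ along the ghosts. For each piece $C$, let $m(C)\ge1$ be the number of arcs of $\bdd\hD$ in its boundary. Then $\sum_C(m(C)-\chi(C))=R-1$. Unless $C$ is a rectangle, meaning that $m(C)=\chi(C)=1$, we have $m(C)\le2(m(C)-\chi(C))$. So at most $2R-2$ arcs of $\bdd\hD$ lie in pieces that are not rectangles. At most $2R$ more lie in rectangles whose inner side is not contained in a flank.

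Suppose that the ghosts $x$ and $x+1$ lie in different blocks and that $(x,x+1)$ is not central. By $(\ddagger)$, the piece between them contains an edge with labels $x$ and $x+1$. By Claim~1, that piece is of one of the two kinds just counted. The only other places where a block can end are the two central corners and the interval between the ghosts $p-1$ and $2$. Hence $\nu\le(4R-2)+3$.
\qed(Claim 2)

\medskip

{\bf Claim 3:} Both the positive and the negative flanks are folded.

\emph{Proof of Claim 3:} Suppose not. In $\pi_1(M)$, the word $w$ is a product of two factors, one for each sign. A factor is conjugate to a central letter if the flanks of that sign are folded, and to $h_\pm$ if they are not. Call $h_\pm$ \emph{symmetric} if it equals its inverse as a cyclic word.

\textbf{Case 1:} Each of $h_+$ and $h_-$ that is defined is symmetric.

The letters of a symmetric word come alternately from $\pi_1(Z_1)$ and $\pi_1(Z_2)$, so the reflection that inverts it fixes two letters. The word is therefore a product of conjugates of two letters whose squares are trivial. Thus $w$ is a product of conjugates of such letters and of at most one other letter. Choose $i$ so that this other letter, if present, does not come from $\pi_1(Z_i)$, and project $\pi_1(M)$ onto $\pi_1(Z_i)$. Since $w$ normally generates $\pi_1(M)$, the nontrivial group $\pi_1(Z_i)$ is normally generated by involutions.

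The group of a closed orientable prime $3$-manifold is either torsion-free or finite with at most one involution. So $M$ has a prime summand with group $\mathbb Z/2$. This summand is $\mathbb{RP}^3$~\cite{MoT}, contrary to our assumption.

\textbf{Case 2:} At least one of $h_+$ and $h_-$ is defined and not symmetric.

Among those that are not symmetric, choose one whose primitive root is longest, say $h_+$. Let $\Omega$ be the lexicographically least cyclic rotation of this root, for some ordering of the letters. No nonempty proper prefix of $\Omega$ is a suffix of $\Omega$. Hence distinct occurrences of $\Omega$ in a word are disjoint, and $\Omega$ does not occur in a periodic word of smaller period. The same is true of $\Omega^{-1}$.

For a word $W$, let $\Phi(W)$ be the number of occurrences of $\Omega$ minus the number of occurrences of $\Omega^{-1}$. For a cyclic word, count per period in the associated periodic word. Then $\Phi(W^{-1})=-\Phi(W)$, and deleting a letter, so as to cut the word there, changes the total count by at most $1$.

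Put $\sigma=\Phi(h_+)+\Phi(h_-)$, where the second term is $0$ if $h_-$ is not defined. We have $\Phi(h_+)>0$. By the choice of $\Omega$, we can have $\sigma=0$ only if $h_-=h_+^{-1}$ as cyclic words. In that event $k$ would be null-homologous, whereas it generates the nontrivial group $H_1(M)$. Hence $|\sigma|\ge1$.

For a path in $D'$ with its ends on $P$, let $\Phi$ denote the count on the geodesic between the corresponding edges of $\cT$. We estimate it on the boundary of $D'$, with every boundary component oriented in the direction of increasing labels.

On a folded flank, the geodesic is trivial or spells $U_0e_0U_0^{-1}$ for a letter $e_0$ and a prefix $U_0$ of $U$. So $|\Phi|\le1$ there. On an unfolded flank of a run with $j$ vertices, delete the letters $\alpha$ and $\alpha'$. The counts on $U$ and $U^{-1}$ cancel, and what remains is the cyclic word $h_\pm^j$ with one letter deleted. So $\Phi$ is within $3$ of $j\Phi(h_\pm)$. The sum $\Phi_{\rm in}$ over all flanks therefore satisfies
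\[
|\Phi_{\rm in}-v\sigma|\le6R.
\]
The same deletions in the cyclic word $w$ give $|\Phi(w)-\sigma|\le6$.

Cut $\bdd\hD$ into $\nu$ arcs at the first ghost of each block. The geodesic for one of these arcs spells the subword of $w$ between the first and last ghosts of the block, followed by at most one more letter. Each regular label has exactly one ghost, so these subwords are what remains of the cyclic word $w$ after $\nu+2$ letters are deleted. The sum $\Phi_{\rm out}$ over these arcs therefore satisfies
\[
|\Phi_{\rm out}-\sigma|\le\nu+(\nu+2)+6.
\]

Now triangulate $D'$, using as vertices only the $2R+\nu$ endpoints of the flanks and of these arcs. There are $2R+\nu-2\chi(D')=4R+\nu-2$ triangles. The three geodesics coming from a lifted triangle form a tripod in $\cT$. Occurrences contained in a leg of the tripod cancel, so the sum of $\Phi$ around the triangle has absolute value at most $3$. Summing over all triangles, the interior edges cancel, and we get $|\Phi_{\rm in}-\Phi_{\rm out}|\le3(4R+\nu-2)$. With Claim~2 and \eqref{eq:R}, this gives
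\[
v-1\le(v-1)|\sigma|\le18R+5\nu+2\le38R+7<0.76\,v+7.
\]
This is false for $v>200$.
\qed(Claim 3)

\medskip

By Claim~3, $w$ is a product of conjugates of the two central letters. Its image in each $\pi_1(Z_i)$ is nontrivial. So both central letters are nontrivial, and the two central arcs lie on opposite sides of $\hP$.

So far we have found the band of Lemma~\ref{lem:band} only up to homotopy. The remaining two claims find it in $D$.

\medskip

{\bf Claim 4:} Let $E_0,\dots,E_j$, with $j\ge1$, be edges at a vertex of $\cT$. Suppose that for each $i\geq 1$ some axis passes from $E_{i-1}$ to $E_i$, in the positive direction, along a central corner. If $E_j=E_0$, then $j>200$.

\emph{Proof of Claim 4:} Say the vertex lies over $Z_i$. All the corners run along the central arc $H\subset Z_i$, whose letter we denote by $e$. Joining them by paths in the lifts of $P$ gives a loop in a simply connected region of $\widetilde X$. Its projection lies on the torus obtained by tubing $\hP$ along $H$, runs $j$ times over the tube in one direction, and is null-homotopic in the exterior of $H$ in $Z_i$.

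By the loop theorem, the torus compresses in that exterior. The compressing disk, together with $\hP\cup H$, exhibits a summand of $M$ with a genus one Heegaard splitting whose fundamental group is generated by $e$. As $e\ne1$ and $e^j=1$, this summand is a lens space whose order divides $j$. Hence $j>200$.
\qed(Claim 4)

\medskip

{\bf Claim 5:} Some edge of $\cE$ belongs to a family of $n$ edges as in Lemma~\ref{lem:band}.

\emph{Proof of Claim 5:} Let $\epsilon\in\cE$ run from $z$ to $z'$. Its two \emph{tips} are the edge ends labeled $a+m_+-1$ at $z$ and $b+m_--1$ at $z'$. Each immediately precedes a central corner. A tip is \emph{good} if it belongs to $\epsilon$, or to an edge parallel to $\epsilon$ in $D$ on the side of the corresponding flank. Otherwise it is \emph{bad}. If both tips of $\epsilon$ are good, then the edges from one to the other form the required family of $m_++m_--1=n$ edges. So it suffices to show that there are fewer than $|\cE|=v-R$ bad tips.

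At most two tips are ghosts. Cut $D'$ along the edges containing the other bad tips. For each resulting region $C$, let $q(C)$ be the number of copies of these edges in its boundary, and let its \emph{weight} be the number of central corners in its boundary. The total weight is at most $2v$. Call $C$ a \emph{monogon} or a \emph{rectangle} if it is a disk with $q(C)=1$ or $q(C)=2$, respectively. The region containing $\bdd\hD$ is not a disk. Move the $2R$ endpoints of the flanks slightly off the edges, and call a region \emph{exceptional} if it contains one of them.

Consider a monogon that is not exceptional. The ends of its arc in the flank map to the same edge at the center. By Claim~4, its weight is $0$ or greater than $200$. Weight $0$ would mean that its edge is parallel to the adjacent edge of $\cE$ and that its tip is good. So its weight is greater than $200$.

The rectangles that are not exceptional join the cutting edges into maximal \emph{chains}; a chain may be a single edge. Each of the two long sides of a chain lies in a flank. We show that a part of a chain with three bad tips on one long side has weight greater than $200$.

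Suppose otherwise, and lift the part between the first and third tips. Let $c_1$ be the center of the flank containing the tips, and let $c_2$ be the center of the opposite flank. By Claim~4, the tips map to three distinct edges at $c_1$. These edges also lie in the image of the opposite side. Again by Claim~4, the rays visited by the opposite side leave $c_2$ along distinct edges, so its image can branch only at $c_2$. Hence $c_1=c_2$. The boundary of this part of the chain runs along both flanks in the same direction with respect to the labels. It therefore gives a closed sequence as in Claim~4 with $2\le j\le200$, a contradiction.

It follows that a chain of weight $\omega$ has at most $2+2\omega/200$ bad tips on each long side, and so at most $4+4\omega/200$ in all.

It remains to count the chains. Let $N_1$ be the number of monogons and $N_2$ the number of exceptional rectangles. We have $\sum_C(q(C)/2-\chi(C))=R-1$, and a region that is neither a monogon nor a rectangle satisfies $q(C)\le6(q(C)/2-\chi(C))$. So the sum of $q(C)$ over those regions is at most $6R+3N_1$. Every chain has two ends, so the number of chains is at most
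\[
\tfrac12\big(N_1+2N_2+6R+3N_1\big)=3R+2N_1+N_2\le7R+2\omega_1/200.
\]
Here $\omega_1$ is the total weight of the monogons that are not exceptional, and we have used that at most $2R$ regions are exceptional. The chains have total weight at most $2v-\omega_1$. The number of bad tips is therefore at most
\[
2+4\Big(7R+\frac{2\omega_1}{200}\Big)+\frac{4(2v-\omega_1)}{200}\le2+28R+0.08\,v.
\]
By \eqref{eq:R} and $v>200$, this is less than $0.65\,v$, and hence less than $v-R$.
\qed(Claim 5)

\medskip

Claim~5 provides $n$ parallel edges, and the arcs of $k$ at the two ends of this family are the central arcs, which lie on opposite sides of $\hP$. Lemma~\ref{lem:band} now gives Conclusion~(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
The order of a lens space summand of $K(r)$ is at least $2$ and divides $|H_1(K(r))|=|r|$. In the first case it is therefore greater than $200$. In the second case, uniqueness of prime decomposition shows that the only lens space summand has order $|r|>200$. Either way, Conclusion~(2) of Theorem~\ref{thm:main} fails, so Conclusion~(1) holds.
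\end{proof}

\section{Questions}

Theorem~\ref{thm:main} reduces the Cabling Conjecture to surgeries that have one of finitely many lens spaces as a summand.

\subsection{Small lens spaces}
More careful counting should lower the constant $200$. However, Lemma~\ref{lem:wide} requires $l\ge5$, so the smallest orders need a different idea.

\begin{question}
If $K(r)$ is reducible and has $\mathbb{RP}^3$ as a summand, must $K$ be a cable knot?
\end{question}

Lemma~\ref{lem:band} makes no assumption on $l$. A positive answer to the next question would therefore prove the conjecture.

\begin{question}
Under the assumption $(*)$, can $D$ always be isotoped so that $D\cap P$ contains a family of edges as in Lemma~\ref{lem:band}?
\end{question}

\subsection{Bridge distance}
A counterexample has bridge distance at most two~\cite{BCJTT2}, and the links of distance two fall into the three classes of~\cite{BCJTT}. Our argument does not use this structure.

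\begin{question}
For a knot in one of these classes, can the tangle decomposition or the band be used to choose a web whose vertices all lie on Scharlemann faces?
\end{question}

\end{document}
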